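\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}[1]{\mathbf{P}\left\{#1\right\}}
\newcommand{\E}[1]{\mathbf{E}\left[#1\right]}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{An asymptotic formula for the integers\\ without two close divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the number of integers up to $x$ with no two divisors $d<d'<2d$ is
$(F(\log\log x)+o(1))\,x(\log x)^{-\beta}(\log\log x)^{-3/2}$, where
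$\beta=1-(1+\log\log3)/\log3$ and $F$ is positive, analytic and periodic. We also obtain a
local limit theorem for the number of prime factors of these integers.
\end{abstract}

\section{Introduction}

The theorem of \citet{MT}, which confirmed an old conjecture of \citet{E48,E79}, says that
almost every integer has two divisors $d<d'<2d$. In other words, if $R(x)$ counts the integers
up to $x$ with no such pair, then $R(x)=o(x)$. It is natural to ask how large $R(x)$ really
is. The best bounds we know of in the literature are those of \citet{Stef} (see also the survey
of \citealp{Ten}): for some $c_0>0$,
\[
\frac{x}{(\log x)^{\beta+o(1)}}\le R(x)\ll xe^{-c_0\sqrt{\log\log x}},
\qquad \beta=1-\frac{1+\log\log3}{\log3}=0.00415\ldots.
\]

The question can be recast in terms of a random walk. A squarefree integer with $k$ prime
factors has $3^k$ ratios $d/d'$. The logarithms of the ratios formed from primes below
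$\exp(e^t)$ occupy a range of length about $e^t$. So one expects an integer $m$ to be free of
close divisors only if the walk
\[
t\longmapsto \#\{p\mid m:\log\log p\le t\}\cdot\log3-t
\]
never climbs far above zero. For a typical $m$ this walk has drift $\log3-1>0$. Removing the
drift costs a factor $(\log x)^{-\beta}$, and what remains is a ballot problem.

\citet{ABR} showed that a centred walk with finite variance stays on one side of zero for $n$
steps, and finishes close to zero, with probability of order $n^{-3/2}$. Their proof cuts the
walk in three. The first piece is read forwards, the last is read backwards, and the middle
piece serves only to join these two independent ends. We apply the same cut to the prime factors
of an integer. The small primes and the large primes each contribute one random parameter, and
the primes in between contribute a ballot probability. The outcome is the formula
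\begin{equation}\label{eq:main}
R(x)=\big(F(\log\log x)+o(1)\big)\frac{x}{(\log x)^{\beta}(\log\log x)^{3/2}},
\end{equation}
where $F$ is a positive analytic function of period $\log3$. (The ratio $2$ plays no special
role, and we allow any fixed ratio $c>1$.)

Ballot estimates were used by \citet{FordH} to find the order of the number of integers with a
divisor in a given interval, and by \citet{EFG} for the probability that a permutation fixes a
set of size $k$. The work closest to ours is that of \citet{GS}, who gave an asymptotic formula,
with a periodic factor, for the latter probability. We owe to them the shape of
\eqref{eq:main}, and the plan of tilting a Poisson process, conditioning on its two ends and
looking for a Poisson law. We do not use their theorems. Their problem asks for a
representation to exist, whereas ours asks for none to exist, so we need a separate argument to
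rule out walks that climb high. Our proof has three steps:
\begin{enumerate}
\item use a supermartingale to show that high walks contribute little;
\item for the other walks, show that the number of near-coincidences is approximately Poisson,
with a mean that factors over the two ends;
\item return to the integers, using a dilation to deal with the constraint $m\le x$.
\end{enumerate}
The first step builds on an idea of \citet{MT}: a second moment bounds from below the measure of
the set of logarithmic ratios, and a new prime may then fall in that set. In the second step,
the computation of factorial moments by sorting sign matrices according to rank follows work on
number partitioning \citep{BCMN}.

\subsection*{Outline}
Section \ref{sec:formula} contains the precise form of \eqref{eq:main} and deduces it from three
statements about a Poisson process. These are proved in Section \ref{sec:walk}. Section
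\ref{sec:conclusion} lists some questions that we leave open.

\section{An asymptotic formula}\label{sec:formula}

We use throughout the constants
\[
\lambda=\frac1{\log3}=0.9102\ldots,\qquad \kappa=\lambda\log\log3=0.0856\ldots,\qquad
\beta=1-\lambda-\kappa .
\]
Fix $c>1$, and call a positive integer \emph{exceptional} if it has no divisors $d<d'<cd$.
Divisors of exceptional integers are exceptional. Let $R(x)$ count the exceptional integers up to
$x$, and let $R(x,k)$ count those with exactly $k$ distinct prime factors. Put
$\cM(x)=x(\log x)^{-\beta}(\log\log x)^{-3/2}$. Let $\cL$ be the class of finite-valued functions
on $\R$ of the form
\[
\Phi(w)=e^{\kappa w}\int_{[0,\infty)}\exp(-\sigma e^w)\,\mu(d\sigma),
\qquad\mu\text{ a nonnegative measure}.
\]

\begin{thm}\label{thm:main}
For each $c>1$ there is a positive function $\Phi\in\cL$, decaying exponentially at $\pm\infty$,
such that
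\[
\sum_{k\ge0}\left|\frac{R(x,k)}{\cM(x)}-\Phi(k\log3-\log\log x)\right|\longrightarrow0
\qquad(x\to\infty).
\]
In particular \eqref{eq:main} holds with $F(t)=\sum_{k\in\Z}\Phi(k\log3-t)$. The function $F$ is
positive and real analytic, has period $\log3$, and differs from its mean by less than $10^{-4}$
times that mean.
\end{thm}

We first assemble the tools for the proof. The class $\cL$ is closed under sums, positive
multiples and translations. It is also closed under finite pointwise limits, by the continuity
theorem for Laplace transforms \citep[XIII.1, Theorem 2a]{Feller}. If $\Phi\in\cL$, then
$e^{-\kappa w}\Phi(w)$ is nonincreasing and, because $te^{-t}\le e^{-t/2}$,
\begin{equation}\label{eq:lip}
|\Phi'(w)|\le\Phi(w)+2\Phi(w-\log2).
\end{equation}

Let $0<u_1<u_2<\cdots$ be the arrival times of a Poisson process $N$ of rate $\lambda$. Set
\[
a_i=e^{u_i},\quad W(t)=N(t)\log3-t,\quad W^*(t)=\sup_{u\le t}W(u),\quad
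\Sigma(t)=\sum_{u_i\le t}a_i .
\]
A \emph{window} is a bounded open symmetric set $D\subset\R$ containing $0$, and $|D|$ is its
Lebesgue measure. A vector $a\in\R^n$ \emph{avoids} $D$ if $\epsilon\cdot a\notin D$ for every
nonzero $\epsilon\in\{-1,0,1\}^n$. We write $A_D(t)$ for the event that $(a_i:u_i\le t)$ avoids
$D$. If $w=n\log3-U$, then $\lambda^{-n}e^{\lambda U}=e^{(1-\beta)U+\kappa w}$. Hence every Borel
set $\mathcal E\subset\{0<u_1<\dots<u_n\le U\}$ has volume
\begin{equation}\label{eq:tilt}
\operatorname{vol}(\mathcal E)=e^{(1-\beta)U+\kappa w}\,
\p{N(U)=n,\ (u_1,\dots,u_n)\in\mathcal E}.
\end{equation}

Restrict volume to those $0<u_1<\dots<u_n$ for which $(a_1,\dots,a_n)$ avoids $D$, and let
$\rho_n^D(v)$ be the resulting density of $v=\log(a_1+\dots+a_n)$. In the coordinates
$a=e^v\alpha$, volume is the product of $dv$ and a measure on the simplex $\sum\alpha_i=1$. We
take $\rho_n^D(v)$ to be the measure of the set of increasing $\alpha$ such that $e^v\alpha_1>1$
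and $e^v\alpha$ avoids $D$. Then
\begin{equation}\label{eq:dilate}
\rho_n^{D'}(v)\le\rho_n^{D}(v+t)\qquad\text{whenever }t\ge0\text{ and }e^{-t}D\subset D'.
\end{equation}
A \emph{test function} is a continuous probability density $\psi$ supported in $[-1,0]$. With
$U=n\log3-w$, define
\begin{align}
\Phi_n^{D,\psi}(w)&=U^{3/2}e^{-(1-\beta)U}\int\psi(v-U)\rho_n^D(v)\,dv\notag\\
&=U^{3/2}e^{\kappa w}\,\E{\psi(\log\Sigma(U)-U);\ A_D(U),\ N(U)=n}.\label{eq:Phin}
\end{align}
The two expressions agree by \eqref{eq:tilt}. The next three results are proved in Section
\ref{sec:walk}, and their constants are absolute.

\begin{thm}\label{thm:upper}
There is $c_1\in(0,1]$ with the following property. Let $0<h\le1$, $D\supset(-h,h)$, $U\ge1$,
$B\ge0$, $n\ge0$ and $w=n\log3-U$. Then
\[
U^{3/2}e^{\kappa w}\,\p{A_D(U),\ N(U)=n,\ W^*(U)\ge B}\ll h^{-1}e^{-c_1(B+|w|)}.
\]
\end{thm}

\begin{thm}\label{thm:limit}
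For every window $D$ and test function $\psi$, the functions $\Phi_n^{D,\psi}$ converge locally
uniformly, as $n\to\infty$, to some $\Phi^{D,\psi}\in\cL$.
\end{thm}

\begin{lem}\label{lem:compare}
There are $c_2\in(0,1]$ and $h_0>0$ such that, for every test function $\psi$:
\begin{itemize}
\item[(i)] if $0<h\le1$ and $D,D'$ are windows with $(-h,h)\subset D\subset D'$, then for all $w$,
\[
\int_w^{w+1}(\Phi^{D,\psi}-\Phi^{D',\psi})\ll h^{-1}|D'\setminus D|^{c_2};
\]
\item[(ii)] if $D$ is a window with $|D|\le h_0$, then $\Phi^{D,\psi}$ is not identically zero.
\end{itemize}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Implied constants in this proof may depend on $c$. Write $L=\log x$, $U=\log L$ and
$w=k\log3-U$.

\medskip\noindent\emph{Replacing primes by intervals.}
If $p$ is the $i$th prime, let $J_p$ be the set of $a>\log 2$ with
$\int_2^{e^a}dt/\log t\in(i-1,i]$. These intervals tile $(\log2,\infty)$, and
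$\int_{J_p}e^a\,da/a=1$. By the prime number theorem with its classical error term,
$|a-\log p|\ll_A(\log p)^{-A}$ for $a\in J_p$ and every $A$.

Let $y$ be large, let $Y\sim\log y$ be the left endpoint of $\bigcup_{p>y}J_p$, and put
$\eta=Y^{-6/c_2}$. Suppose that $p_i>y$ and $a_i\in J_{p_i}$, and that one of the sequences
$(a_i)$, $(\log p_i)$ is increasing with all gaps at least $\log c$. Summing the error terms gives
\begin{equation}\label{eq:couple}
\sum_i|a_i-\log p_i|\le\eta .
\end{equation}

\medskip\noindent\emph{A first bound.}
Let $S_k$ be the sum of $1/m$ over exceptional $m\le x$ with $k$ distinct prime factors. For
$m\le x$ we have $L\le x/m+\sum_{p^j\mid m}\log p$. Summing over $m$ and using Chebyshev's
estimate gives $R(x,k)L\ll x(S_k+S_{k-1})$.

Fix $y$ for the moment in terms of $c$. Let $p_1<\dots<p_n$ be the primes above $y$ dividing an
exceptional $m$ counted by $S_k$, so that $n=k+O(1)$. As $p_{i+1}\ge cp_i$, the sum of $1/m$ over
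all $m$ with these large primes is $O(1/(p_1\cdots p_n))$. By \eqref{eq:couple} this is at most a
constant times the volume of $\prod J_{p_i}$ in the coordinates $u_i=\log(a_i/Y)\in(0,U]$. On
that box, $a/Y$ avoids $(-h,h)$ with $h=(\log c)/(2Y)$. The boxes are disjoint, so
\eqref{eq:tilt} and Theorem \ref{thm:upper} give
\begin{equation}\label{eq:apriori}
R(x,k)\ll\cM(x)e^{-c_1|w|}.
\end{equation}
In particular $R(x)\ll\cM(x)$. It follows that at most $R(x/q)\ll\cM(x)q^{-3/4}$ exceptional
integers up to $x$ are divisible by a given $q$ (use $R(x/q)\le x/q$ when $q>\sqrt x$).

\medskip\noindent\emph{Upper and lower approximations.}
Now let $y$ be any large number. Choose $K=K(y)$ so that the sum of $m^{-3/4}$ over $y$-smooth
$m>K$ is at most $y^{-1/2}$. All but $O(y^{-1/2}\cM(x))$ of the exceptional integers up to $x$
then have the form $mp_1\cdots p_n$, where $m\le K$ is $y$-smooth and $y<p_1<\dots<p_n$.

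Let $D_t(m)$ be the set of reals at distance less than $\log c+t$ from $\log(d/d')$ for some
$d,d'\mid m$. The integer $mp_1\cdots p_n$ is exceptional exactly when $m$ is exceptional and
$(\log p_i)$ avoids $D_0(m)$. Fix an exceptional $m$, and take $n=k-\omega(m)$, where $\omega(m)$
is the number of distinct prime factors of $m$. Each box $\prod J_{p_i}$ has mass one for the
measure $\prod e^{a_i}da_i/a_i$. By \eqref{eq:couple}, the number of choices of $(p_i)$ giving an
exceptional integer up to $x$ therefore lies between $I_+$ and $I_-$, where
\[
I_\pm=\int_{Ye^v\le L-\log m\mp\eta}\exp(Ye^v)\,\rho_n^{D_{\pm\eta}(m)/Y}(v)\,dv .
\]
(For the lower bound, \eqref{eq:couple} also shows that the primes are distinct.) The region in
question has volume at most $L$, so the range $Ye^v<L-\sqrt L$ contributes $o(\cM(x))$. In the
remaining range $v=U-\log Y+o(1)$, and the integral of $\exp(Ye^v)$ is
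$(1+o(1))e^{\mp\eta}x/(mL)$.

Put $D^\pm(m)=D_{\pm2\eta}(m)/Y$. Choose $\delta\in(0,1/Y]$ so small that, for all $m\le K$ and
$0\le t\le\delta$,
\[
e^{-t}D_{-2\eta}(m)\subset D_{-\eta}(m)\quad\text{and}\quad e^{-t}D_{\eta}(m)\subset D_{2\eta}(m).
\]
Let $\psi$ be a test function supported in $[-\delta,0]$. Averaging \eqref{eq:dilate} gives
\begin{align*}
\rho_n^{D_\eta(m)/Y}(v)&\ge\int\psi(v'-v)\,\rho_n^{D^+(m)}(v')\,dv',\\
\rho_n^{D_{-\eta}(m)/Y}(v)&\le\int\psi(v'-v-\delta)\,\rho_n^{D^-(m)}(v')\,dv' .
\end{align*}
Theorem \ref{thm:limit} evaluates the right-hand sides. Define $\Psi_y^\pm\in\cL$ by
\[
\Psi_y^\pm(w)=Y^{\beta-1}\sum_m\frac1m\,\Phi^{D^\pm(m),\psi}\big(w+\log Y-\omega(m)\log3\big),
\]
where the sum is over exceptional $y$-smooth $m\le K$. We have shown that, as $x\to\infty$ with
$y$ fixed and $w$ bounded,
\begin{equation}\label{eq:sandwich}
e^{-\eta}\Psi_y^+(w)-o(1)\le\frac{R(x,k)}{\cM(x)}
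\le e^{\eta+\delta}\Psi_y^-(w-\delta)+O(y^{-1/2})+o(1).
\end{equation}

\medskip\noindent\emph{Closing the gap.}
Clearly $\Psi_y^+\le\Psi_y^-$. If $d(m)$ is the number of divisors of $m$, then
$|D^+(m)\setminus D^-(m)|\ll\eta\,d(m)^2$. The sum of $d(m)^2/m$ over $y$-smooth $m$ is $O(Y^4)$.
So Lemma \ref{lem:compare}(i), with $h=(\log c)/(2Y)$, gives
\[
\int_w^{w+1}(\Psi_y^--\Psi_y^+)\ll Y^5\eta^{c_2}=Y^{-1}\qquad\text{for all }w .
\]
Every real $w$ arises from arbitrarily large $x$ and suitable $k$. Thus \eqref{eq:apriori} and
\eqref{eq:sandwich} show that $\Psi_y^+\ll1$, uniformly in $y$ and $w$. Since
$e^{-\kappa w}\Psi_y^-(w)$ is nonincreasing, the last display gives $\Psi_y^-\ll1$ as well. By
\eqref{eq:lip}, both functions are Lipschitz uniformly in $y$, and hence
$\sup(\Psi_y^--\Psi_y^+)\ll Y^{-1/2}$. Therefore
\[
R(x,k)/\cM(x)=\Psi_y^+(w)+O(Y^{-1/2})+o(1)
\]
for bounded $w$. The left side does not depend on $y$. So $\Psi_y^+$ converges uniformly, as
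$y\to\infty$, to some $\Phi\in\cL$, and $R(x,k)/\cM(x)-\Phi(w)\to0$ uniformly for bounded $w$.
By \eqref{eq:apriori} we have $\Phi(w)\ll e^{-c_1|w|}$, and we may sum over $k$. Also
$\Phi\ge e^{-\eta}\Psi_y^+$. For large $y$, Lemma \ref{lem:compare}(ii) applies to the term $m=1$,
so $\Phi$ is nonzero and hence positive everywhere.

\medskip\noindent\emph{The function $F$.}
Since $\Phi$ is bounded, its measure $\mu$ has no atom at $0$. Thus
$F(t)=\int\sigma^{-\kappa}g(t-\log\sigma)\,\mu(d\sigma)$, where
\[
g(t)=\sum_{k\in\Z}\exp\big(\kappa(k\log3-t)-3^ke^{-t}\big)
=\lambda\sum_{l\in\Z}\Gamma(\kappa+2\pi i\lambda l)\,e^{2\pi i\lambda lt}
\]
by Poisson summation. For $|\xi|\ge2\pi\lambda$, the product formulas for $\Gamma$ and $\cosh$ give
\[
\frac{|\Gamma(\kappa+i\xi)|}{\Gamma(\kappa)}
=\prod_{j\ge0}\Big(1+\frac{\xi^2}{(\kappa+j)^2}\Big)^{-1/2}
\le\frac{\kappa}{|\xi|}\sqrt{\frac{1+4\xi^2}{\cosh\pi\xi}}\le\frac14e^{-\pi|\xi|/2}.
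\]
So the $l$th Fourier coefficient of $F$, for $l\ne0$, has modulus at most
$\frac14e^{-\pi^2\lambda|l|}$ times the mean of $F$. As $e^{-\pi^2\lambda}<1.3\cdot10^{-4}$, the
remaining assertions follow.
\end{proof}

\section{The random walk estimates}\label{sec:walk}

We begin with an informal picture. The first $k$ points have $3^k$ signed sums, lying in a range
of length about $a_k$. If these sums are well spread, the next point lands near one of them with
substantial probability whenever $W$ is high. The danger is that the sums cluster. However,
clustering is caused by new points that fall near differences of old sums, and this happens at a
rate comparable to the rate at which close pairs appear. Section \ref{sec:high} compares the two
rates. The comparison shows that reaching height $B$ without a close pair has probability
$O(e^{-B/11})$, which is enough because $\kappa<1/11$.

A walk that stays low is far below zero except near its two ends. The points near the start
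enlarge $D$ to a set that must be avoided, and the points near the finish determine the density
of the signed sums at zero. In Section \ref{sec:poisson} we shake the largest points by a little
Gaussian noise. Typical sign vectors are nearly orthogonal, so the noise moves their sums almost
independently, and a Poisson law results.

Primes do not appear in this section, and $x$ and $y$ now denote heights. We write
$W_n=W(u_n)=n\log3-u_n$ and $W_n^*=\max_{0\le k\le n}W_k$, with $u_0=0$. The walk $(W_n)$ has mean
zero and its steps are at most $\log3$.

\subsection{Two preliminary lemmas}

We need the constant in the ballot estimate as well as its order, so we quote Theorem 1 of
\citet{FordS}.

\begin{thm}[\citealp{FordS}]\label{thm:ford}
Let $\xi_1\le\dots\le\xi_n$ be the order statistics of $n\ge1$ independent uniform variables on
$[0,1]$. Uniformly for $u,v>0$ with $u'=u+v-n>0$,
\[
\p{\xi_i\ge(i-u)/v\text{ for all }i}=1-e^{-2uu'/n}+O\big((u+u')/n\big).
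\]
\end{thm}

Take $u=\lambda x$ and $v=\lambda t$. If $x,y,t>0$ and $n=\lambda(t+x-y)$ is a positive integer, we
obtain
\begin{equation}\label{eq:ford}
\p{W^*(t)\le x\mid N(t)=n}=1-e^{-2\lambda^2xy/n}+O\big((x+y)/n\big).
\end{equation}
For $U\ge10$, let $\cT$ consist of the points $i$ and $U-i$ for integers $0\le i\le U/2-1$. This
grid cuts $(0,U]$ into \emph{cells} of lengths between $1$ and $4$. On each cell, $W$ exceeds its
value at the right endpoint by at most $4$. Put
\[
Z_\ell=\sum_{t\in\cT,\ \ell\le t\le U-\ell}e^{W(t)},\qquad
\cK_B=\{W^*(U)\le B,\ W(U)\ge-B\}.
\]

\begin{lem}\label{lem:ballot}
For $x,y,t,n,\ell\ge0$ and $B\ge1$:
\begin{itemize}
\item[(i)] $\p{W^*(t)\le x,\ W(t)=x-y}\ll(1+x)(1+y)(1+t)^{-3/2}$;
\item[(ii)] $\p{W_n^*\le x,\ x-y-1<W_n\le x-y}\ll(1+x)(1+y)(1+n)^{-3/2}$;
\item[(iii)] $\E{Z_\ell;\cK_B}\ll e^{2B}(1+\ell)^{-1/2}U^{-3/2}$, and so
$\p{\cK_B}\ll e^{2B}U^{-3/2}$;
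\item[(iv)] $\E{\Sigma(t);\cK_B}\ll e^{2B}e^tU^{-3/2}$ for $t\le U$.
\end{itemize}
\end{lem}

Part (ii) is the upper bound of \citet{ABR} for this walk, with a general starting height.

\begin{proof}
Increasing $x$ and $y$ by one in \eqref{eq:ford} bounds the conditional probability there by
$O((1+x)(1+y)/(1+n))$. The probability that $N(t)=n$ is $O((1+\max\{n,t\})^{-1/2})$, and it is
exponentially small in $t$ when $n<\lambda t/2$. This proves (i), and also (i) with $1+n$ in
place of $1+t$. For (ii), put $t=n\log3-x+y+1$. On the event in (ii) we have $u_n\in[t-1,t)$, so
$N(t)=n$ with conditional probability at least $e^{-\lambda}$. Now apply the second form of (i).

For (iii), apply (i) on $[0,t]$ and on $[t,U]$, and sum over the values of $W(t)$ and $W(U)$. This
gives $\E{e^{W(t)};\cK_B}\ll B^3e^B(1+t)^{-3/2}(1+U-t)^{-3/2}$. Sum over $t$, and note that
$Z_0\ge1$. Finally, if $\cK_B$ holds after one arrival is added, then $\cK_{B+2}$ held before.
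The Mecke formula thus bounds the left side of (iv) by $\lambda\int_0^te^u\,\p{\cK_{B+2}}du$.
\end{proof}

Fix an integer $\ell\in[0,U/2-1]$. Let $\cG$ be the $\sigma$-field generated by the number of
arrivals in each cell and by the positions of the arrivals in $(0,\ell]$. List the $a_i$ with
$\ell<u_i\le U$ as $b_1,\dots,b_m$, taking the cells in increasing order and using a uniformly
random order within each cell. Let $t_k$ be the right endpoint of the cell of $b_k$. Given $\cG$,
the $b_k$ are independent, and $b_k$ has density at most $e^{4-t_k}$. With $q_k=3^ke^{-t_k}$ we
have
\begin{equation}\label{eq:q}
\sum_{k:\,t_k=t}q_k\le\tfrac32\,3^{-N(\ell)}e^{W(t)}.
\end{equation}
Let $\Lambda$ be an $r\times m$ matrix of rank $r$ with entries in $\{-1,0,1\}$. Its
\emph{pivots} $k_1>\dots>k_r$ are the indices of the columns that are not in the span of the
columns to their right. In a uniformly chosen matrix with given pivots, the columns to the left
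of $k_r$ are independent and uniform on $\{-1,0,1\}^r$.

\begin{lem}\label{lem:rank}
For each such $\Lambda$ let $f_\Lambda\ge0$ be a $\cG$-measurable integrable function on $\R^r$.
Then
\[
\sum_\Lambda\E{f_\Lambda(\Lambda b)\mid\cG}\ll_r\sum_{k_1>\dots>k_r}q_{k_1}\cdots q_{k_r}\,
\operatorname{av}\|f_\Lambda\|_1,
\]
where the average is over the matrices with pivots $k_1,\dots,k_r$.
\end{lem}

\begin{proof}
The pivot columns form an integer matrix with nonzero determinant. Conditioning on the other
coordinates of $b$, we see that $\Lambda b$ has density at most $\prod_ie^{4-t_{k_i}}$. A subspace
of dimension $i$ contains at most $3^i$ vectors with entries in $\{-1,0,1\}$. So each column
strictly between $k_{i+1}$ and $k_i$ has at most $3^i$ possible values, where $k_{r+1}=0$. The
columns to the right of $k_1$ vanish. There are therefore at most $3^{r^2+k_1+\dots+k_r}$
matrices with the given pivots.
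\end{proof}

The event $\cK_B$ is contained in a $\cG$-measurable subset of $\cK_{B+4}$. Taking $r=1$ and
$\ell=0$, and using Lemma \ref{lem:ballot}(iii), we get for every Borel set $G$
\begin{equation}\label{eq:first}
\p{\cK_B,\ \epsilon\cdot(a_1,\dots,a_{N(U)})\in G\text{ for some }\epsilon\ne0}
\ll e^{2B}|G|\,U^{-3/2}.
\end{equation}

\subsection{Walks that climb high}\label{sec:high}

Here we prove Theorem \ref{thm:upper}, for which we may take $D=(-h,h)$. Given the $a_i$, let
$S_k=\zeta+\epsilon_1a_1+\dots+\epsilon_ka_k$, where $\zeta$ is uniform on $D$, each $\epsilon_i$ is
uniform on $\{-1,0,1\}$, and these are independent. Let $f_k$ be the density of $S_k$, let
$D_k=\{f_k>0\}$, and let $\varrho_k$ be the density of the difference of two independent copies
of $S_k$. We say that step $k$ is \emph{safe} if $a_k\notin D_{k-1}$. The vector
$(a_1,\dots,a_n)$ avoids $D$ exactly when the first $n$ steps are safe; call this event $A_n$.

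Put $V_k=\int f_k^2$. Expanding the square gives
\begin{equation}\label{eq:V}
3V_{k+1}=V_k+\tfrac43\varrho_k(a_{k+1})+\tfrac23\varrho_k(2a_{k+1}).
\end{equation}
For $k\ge1$, let $\cF_k=\sigma(a_1,\dots,a_k)$ and
\[
v_k=a_k^{-2}\int t^2f_{k-1}(t)\,dt,\qquad Y_k=a_kV_k+0.4\,v_k,\qquad G_k=e^{W_k}Y_k .
\]
The quantities $v_k$ and $Y_k$ are unchanged if $h$ and all the $a_i$ are multiplied by a common
factor. The variable $S_k/a_k$ has variance $v_k+\frac23$, so the Chebyshev and Cauchy--Schwarz
inequalities give $a_kV_k\gg(v_k+\frac23)^{-1/2}$. Hence $Y_k\gg1$. Set $s=1/11$.

\begin{lem}\label{lem:super}
For $k\ge1$, $\E{G_{k+1}^s;\ a_{k+1}\notin D_k\mid\cF_k}\le G_k^s$.
\end{lem}

\begin{proof}
Condition on $\cF_k$, rescale so that $a_k=1$, and write $V,v,Y$ for $V_k,v_k,Y_k$. Then
$r=a_{k+1}$ has density $\lambda r^{-1-\lambda}$ on $(1,\infty)$. By \eqref{eq:V}, the ratio
$\Gamma=G_{k+1}/G_k$ satisfies
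\begin{equation}\label{eq:Gamma}
Y\Gamma=V+\tfrac43\varrho_k(r)+\tfrac23\varrho_k(2r)+1.2\,(v+\tfrac23)r^{-3}.
\end{equation}
The two middle terms together have mean $\mathbf E\varphi(|T|)$, where $T$ has density
$\varrho_k$ and
\[
\varphi(t)=\tfrac23\lambda t^{-1-\lambda}\one_{t\ge1}+\tfrac16\lambda(t/2)^{-1-\lambda}\one_{t\ge2}.
\]
The function $\varphi$ vanishes on $[0,1)$. It is at most $0.61$ on $[1,2)$, at most $0.32$ on
$[2,3)$, and at most $0.15$ on $[3,\infty)$. We can write $T$ as the sum of a continuous variable
$T'$ and an independent variable taking the values $-2,\dots,2$ with probabilities
$(1,2,3,2,1)/9$. According as $\lfloor|T'|\rfloor$ is $0$, $1$, $2$ or larger, the conditional
mean of $9\varphi(|T|)$ is at most $2.15$, $2.62$, $2.63$ or $2.15$. So
$\mathbf E\varphi(|T|)<0.3$. Also $\E{3r^{-3}}=3\lambda/(\lambda+3)<0.7$. Therefore
\begin{equation}\label{eq:loss}
Y(\mathbf E\Gamma-1)\le0.3+0.28(v+\tfrac23)-0.4v\le0.49-0.12v .
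\end{equation}

Let $q=\p{r\in D_k}$. Since $D_k\supset1+D_{k-1}$ and $\lambda<1$, we have
$q\ge\lambda\int_{D_{k-1}\cap(0,\infty)}(1+t)^{-2}dt$. The density $f_{k-1}$ is even, so the
Jensen and Cauchy--Schwarz inequalities give
\[
\frac1{4(1+\sqrt v)^2}\le\left(\int_0^\infty\frac{f_{k-1}(t)}{1+t}\,dt\right)^2
\le\frac{V_{k-1}}2\cdot\frac q\lambda .
\]
By \eqref{eq:V}, $V_{k-1}\le3V$. Moreover $11\lambda/6>5/3$,
$(1+\sqrt v)^2\le\frac94+\frac95v$, and $1/t\ge\frac25-\frac t{25}$ for $t>0$. Hence
\begin{equation}\label{eq:gain}
11\,qV\ge\tfrac53(1+\sqrt v)^{-2}\ge\tfrac53(0.31-0.072v)\ge0.51-0.12v .
\end{equation}
Comparing \eqref{eq:loss} with \eqref{eq:gain}, we find $s(\mathbf E\Gamma-1)\le qV/Y$.

By concavity $\Gamma^s\le1-s+s\Gamma$. The right side is always at least $V/Y$, since $V/Y\le1$ and
$\Gamma\ge V/Y$ by \eqref{eq:Gamma}. Thus
\[
\E{\Gamma^s;\ r\notin D_k}\le\E{1-s+s\Gamma}-qV/Y\le1 .\qedhere
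\]
\end{proof}

For $k\ge1$, let $T$ be the least $i\ge1$ with $W_{k+i}\ge W_k+1$. We call these $T$ steps the
\emph{excursion} from time $k$. It is almost surely finite, and it gains height between $1$ and
$1+\log3$.

\begin{lem}\label{lem:excursion}
For $k,i\ge1$, $\E{1+G_{k+i}/G_k;\ T=i\mid\cF_k}\ll i^{-3/2}$.
\end{lem}

\begin{proof}
Rescale and shift indices so that $k=0$, $a_0=1$, $W_0=0$ and $G_0=Y_0\gg1$. Lemma
\ref{lem:ballot}(ii) has two consequences. First, the walk first reaches a height $x>0$ at step
$j$ with probability $O((1+x)j^{-3/2})$. In particular $\p{T=i}\ll i^{-3/2}$. Second, for fixed
$\theta>0$,
\begin{equation}\label{eq:below}
\E{e^{\theta W_l}(2-W_l);\ T>l}\ll_\theta(1+l)^{-3/2}.
\end{equation}
Iterating \eqref{eq:V}, we have
\[
G_i=V_0+\sum_{l=0}^{i-1}3^l\Big(\tfrac43\varrho_l(a_{l+1})+\tfrac23\varrho_l(2a_{l+1})\Big)
+0.4\cdot3^ia_i^{-3}\Big(v_0+\tfrac23\sum_{l=0}^{i-1}a_l^2\Big).
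\]
On $\{T=i\}$, the term $V_0$ contributes $O(G_0i^{-3/2})$ to the expectation.

For the $l$th term of the first sum, put $r=a_{l+1}/a_l$. Then
\[
\p{T=i\mid\cF_{l+1}}\ll\one_{T>l}\,(2-W_l)(1+\log r)(i-l)^{-3/2}.
\]
The function $(1+\log r)r^{-1-\lambda}$ is bounded on $(1,\infty)$, and $\varrho_l$ is a
probability density. So $\E{(1+\log r)\varrho_l(ja_lr)\mid\cF_l}\ll1/a_l$ for $j=1,2$. Since
$3^l/a_l=e^{W_l}$, \eqref{eq:below} bounds the contribution of this term by
$O((1+l)^{-3/2}(i-l)^{-3/2})$.

Finally, $3^ia_i^{-3}a_l^2=e^{W_l}\,3^{i-l}(a_l/a_i)^3$. By \eqref{eq:below}, its mean on
$\{T>l\}$ is $O(0.7^{\,i-l}(1+l)^{-3/2})$. The term containing $v_0$ contributes $O(0.7^iG_0)$.
Summing over $l$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $\theta$ be either of $\kappa\pm0.002$, and put $\alpha=s-\theta>0$. Let $\mathcal E(j,n)$ be
the event that $j$ successive excursions from time $k$ last exactly $n$ steps in total, and that
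all these steps are safe. Let $\gamma(j,n)$ be the least constant such that
\[
\E{e^{\theta(W_{k+n}-W_k)}(Y_{k+n}/Y_k)^s;\ \mathcal E(j,n)\mid\cF_k}\le\gamma(j,n)
\]
for all $k\ge1$ and all values of $a_1,\dots,a_k$. On $\mathcal E(j,n)$ the walk has gained height at
least $j$, so the integrand is at most $e^{-\alpha j}(G_{k+n}/G_k)^s$. By Lemma \ref{lem:super} and
optional stopping, the sum of the left side over all $n$ is at most $e^{-\alpha j}$. In particular
$\gamma(j,n)\le e^{-\alpha j}$. Lemma \ref{lem:excursion} gives $\gamma(1,n)\ll n^{-3/2}$.

On $\mathcal E(j,n)$, some excursion has length at least $n/j$. Suppose that $l$ excursions precede
it. Condition at its end and then at its start, sum over its length, and then sum over its
starting time. For $j,n\ge1$ this yields
\[
\gamma(j,n)\ll(j/n)^{3/2}\sum_{l=0}^{j-1}e^{-\alpha l}\sum_{i=0}^n\gamma(j-1-l,i).
\]
Suppose that $\gamma(j,n)\ll(1+j)^be^{-\alpha j}(1+n)^{-\nu}$ for all $j$ and $n$. The last display
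gives the same bound with $b$ replaced by $b+\frac52$, and with $\nu$ replaced by $\nu+\frac12$ if
$\nu<1$ or by $\frac32$ if $\nu>1$. Starting from $b=0$ and applying this with
$\nu=0,\frac12,\frac34,\frac54$ in turn, we obtain
\[
\gamma(j,n)\ll(1+j)^{10}e^{-\alpha j}(1+n)^{-3/2}.
\]

Now cut the walk between times $1$ and $n$ into $j$ complete excursions and one unfinished
excursion. If $W_n^*\ge B$, then $j\ge B/3-2$. We bound the unfinished excursion by
\eqref{eq:below} and use $Y_k\gg1$. We also have $Y_1\le a_1/h+1$ and $s<\lambda$, so
$\E{e^{\theta W_1}Y_1^s}\ll h^{-1}$. Summing over $j$ and over the starting time of the unfinished
excursion gives
\[
\E{e^{\theta W_n};\ A_n,\ W_n^*\ge B}\ll h^{-1}e^{-\alpha B/4}n^{-3/2}\qquad(n\ge1).
\]
If $N(U)=n$, then $W_n\ge w$ and $W^*(U)=W_n^*$. Apply Markov's inequality, with
$\theta=\kappa+0.002$ if $w\ge0$ and $\theta=\kappa-0.002$ if $w<0$. Since $U/n\ll1+|w|$, the
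theorem follows for $n\ge1$. When $n=0$ we have $w=-U$ and $W^*(U)=0$, and the bound is immediate.
\end{proof}

\subsection{Walks that stay low}\label{sec:poisson}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Fix $D$, $\psi$, $B_0\ge1$ and $\varepsilon>0$. We will find $\Phi_\varepsilon\in\cL$ such that
\begin{equation}\label{eq:goal}
\limsup_{n\to\infty}\sup_{|w|\le B_0}\big|\Phi_n^{D,\psi}(w)-\Phi_\varepsilon(w)\big|\ll\varepsilon,
\end{equation}
with an implied constant depending only on $D$, $\psi$ and $B_0$. This shows that
$(\Phi_n^{D,\psi})$ is locally uniformly Cauchy and that its limit is a pointwise limit of members
of $\cL$, which proves the theorem.

Let $U=n\log3-w$. Let $\tilde\psi(t)=\psi(\log t)$ for $t>0$ and $\tilde\psi(t)=0$ otherwise; this
function is bounded and uniformly continuous. We choose parameters in the order
$B,H,\ell,M,\eta,J$, with $\eta$ small and the others large integers. None of them depends on $n$
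or $w$, and we let $n\to\infty$ last. All estimates are uniform for $|w|\le B_0$.

Let $\cB$ be the event that $W(U)=w$ and that
\[
W(i)\le B\quad\text{and}\quad W(U-i)-W(U)\le B\qquad\text{for all integers }0\le i\le U/2-1 .
\]
Take $B\ge2B_0$. If $W(U)=w$ and $\cB$ fails, then $W^*(U)\ge B/2$. By Theorem \ref{thm:upper},
we can fix $B$ so that restricting \eqref{eq:Phin} to $\cB$ changes it by at most $\varepsilon$.
Write $\Q(\cdot)=U^{3/2}\E{\,\cdot\,;\cB}$. We must estimate
\begin{equation}\label{eq:target}
\Q\big(\tilde\psi(e^{-U}\Sigma(U))\,\one_{A_D(U)}\big).
\end{equation}
The event $\cB$ is $\cG$-measurable and is contained in $\cK_{2B+4}$. So Lemma \ref{lem:ballot}
gives
\begin{equation}\label{eq:Q}
\Q(1)\le\Q(Z_0)\ll_B1,\qquad\Q(Z_\ell)\ll_B\ell^{-1/2},\qquad
\Q\big(e^{-U}\Sigma(U-J)\big)\ll_Be^{-J}.
\end{equation}

\medskip\noindent\emph{Step 1: adding noise.}
Let $\Delta$ be the sum of $D$ and the set of signed sums of $a_1,\dots,a_{N(\ell)}$. It is
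symmetric, and $|\Delta|\le3^{N(\ell)}|D|$. Let $\cP$ be the set of nonzero vectors in
$\{-1,0,1\}^m$ whose last nonzero entry is $1$. Let $X(b)$ be the number of $\epsilon\in\cP$ with
$\epsilon\cdot b\in\Delta$. Then $A_D(U)=A_D(\ell)\cap\{X(b)=0\}$.

Let $\xi\in\R^m$ be independent of $b$ given $\cG$. Its last $M$ coordinates are independent
centred normals of variance $3/(2M)$, and its other coordinates are zero. Put
$X'=X(b+\eta e^U\xi)$, and write $\mathbf P_\xi$ and $\mathbf E_\xi$ for averages over $\xi$ alone.

On $\cB$ we have $N(U)-N(U-i)\ge\lambda(i-B)$ for integers $i\le U/2-1$. So for large $n$ the last
$M$ coordinates of $b$ come from the last $O(B+M)$ cells. After division by $e^U$, each of them has
one of finitely many fixed densities. Translation is continuous in $L^1$. Hence the total variation
distance between the conditional laws of $b$ and $b+\eta e^U\xi$ tends to $0$ with $\eta$, uniformly
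in $n$. The noise changes $e^{-U}\Sigma(U)$ by a centred normal of variance $3\eta^2/2$. Thus, once
$M$ is fixed, we can fix $\eta$ so that \eqref{eq:target} is within $\varepsilon$ of
\begin{equation}\label{eq:noisy}
\Q\big(\tilde\psi(e^{-U}\Sigma(U))\,\one_{A_D(\ell)}\,\mathbf P_\xi\{X'=0\}\big).
\end{equation}

\medskip\noindent\emph{Step 2: the Poisson law.}
Let $\phi$ be the centred normal density with standard deviation $\eta e^U$, and set
\[
\Theta=\sum_{\epsilon\in\cP}(\one_\Delta*\phi)(\epsilon\cdot b).
\]
Write $(X')_r=X'(X'-1)\cdots(X'-r+1)$. We claim that on $\cB$, for each $r\ge1$,
\begin{equation}\label{eq:moments}
\E{\,|\mathbf E_\xi(X')_r-\Theta^r|\ \big|\ \cG}\ll_{r,D}
Z_0^r\Big(Z_\ell+e^{\ell+B}3^{-\sqrt M}+\delta_r(M)+\frac{e^{\ell+B}}{\eta e^U}\Big),
\end{equation}
where $\delta_r(M)$ depends only on $r$ and $M$ and tends to $0$ as $M\to\infty$.

For a matrix $\Lambda$ with $r$ rows, let $\phi_\Lambda$ be the law of $\eta e^U\Lambda\xi$. Then
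\[
\mathbf E_\xi(X')_r=\sum_\Lambda(\one_{\Delta^r}*\phi_\Lambda)(\Lambda b),\qquad
\Theta^r=\sum_\Lambda(\one_{\Delta^r}*\phi^{\otimes r})(\Lambda b).
\]
Both sums run over matrices with rows in $\cP$, and in the first sum the rows are distinct. We
estimate them with Lemma \ref{lem:rank}. By \eqref{eq:q},
\[
|\Delta|\sum_kq_k\ll_DZ_0,\qquad
|\Delta|\sum_{k\le m-\sqrt M}q_k\ll_DZ_\ell+e^{\ell+B}3^{-\sqrt M}.
\]
For the second bound, use \eqref{eq:q} when $t_k\le U-\ell$, and $q_k\le3^ke^{\ell-U}$ otherwise.
In each application of Lemma \ref{lem:rank} below, this bound disposes of the matrices whose
smallest pivot is at most $m-\sqrt M$. We therefore discuss only the others.

\emph{Matrices of rank $r$.} These occur in both sums. The difference of the two summands has
$L^1$ norm at most $|\Delta|^r\|\phi_\Lambda-\phi^{\otimes r}\|$, where $\|\cdot\|$ is the total
variation norm. Among matrices with given pivots, all but at most $\sqrt M+1$ of the last $M$
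columns are independent and uniform on $\{-1,0,1\}^r$. By the law of large numbers, the covariance
matrix of $\Lambda\xi$ tends in probability to the identity as $M\to\infty$. So the average of
$\|\phi_\Lambda-\phi^{\otimes r}\|$ tends to $0$, uniformly over the pivots.

\emph{Matrices of rank $r'<r$ in the first sum.} Keep $r'$ independent rows, forming a matrix
$\Lambda'$, and drop the conditions imposed by the other rows. What is left has $L^1$ norm
$|\Delta|^{r'}$. Each $\Lambda'$ arises from $O_r(1)$ matrices $\Lambda$. A discarded row equals
$z\Lambda'$ for some row vector $z$. If every element of $\{-1,0,1\}^{r'}$ occurred as a column of
$\Lambda'$, then $z$ would have entries in $\{-1,0,1\}$ and $\|z\|_1\le1$. The discarded row would
then be zero or plus or minus a row of $\Lambda'$, which is impossible for distinct elements of
$\cP$. So $\Lambda'$ omits some possible column. Since $m\ge M$, the proportion of matrices with given
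pivots that do so is at most $3^r(1-3^{-r})^{M-\sqrt M-1}$.

\emph{Matrices of rank $r'<r$ in the second sum.} Again keep $r'$ independent rows. Each discarded
factor is at most $|\Delta|/(\eta e^U)\le|D|e^{\ell+B}/(\eta e^U)$, and is also at most $1$.

These three estimates prove \eqref{eq:moments}. Lemma \ref{lem:rank} with $r=1$ also gives
$\E{\Theta\mid\cG}\ll_DZ_0$. By \eqref{eq:Q}, there is therefore $K$, depending only on $B$, $D$ and
$\varepsilon$, such that $\max\{Z_0,\Theta\}>K$ has $\Q$-mass at most $\varepsilon$. Choose $r_0$,
with the same dependence, so that $\Q(1)K^{r_0}/r_0!\le\varepsilon$. Bonferroni's inequalities give
\[
\big|\mathbf P_\xi\{X'=0\}-e^{-\Theta}\big|
\le\sum_{r=1}^{r_0}\big|\mathbf E_\xi(X')_r-\Theta^r\big|+\frac{2\Theta^{r_0}}{r_0!}.
\]
Apply \eqref{eq:moments} on $\{Z_0\le K\}$, and use \eqref{eq:Q}. Take $\ell$ large and then $M$
large. For any fixed $\eta$ and all large $n$, we may then replace $\mathbf P_\xi\{X'=0\}$ by
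$e^{-\Theta}$ in \eqref{eq:noisy} at a cost of $O(\varepsilon)$.

\medskip\noindent\emph{Step 3: separating the ends.}
Let $J\ge\ell$, and let $\hat b_1,\dots,\hat b_{m'}$ be the numbers $e^{-U}a_i$ with $U-J<u_i\le U$.
Their law does not depend on $U$. Let $\phi_\eta$ be the centred normal density with standard
deviation $\eta$, and put
\[
\tau=3^{-N(\ell)}|\Delta|,\qquad
\Xi=\frac1{2\cdot3^{m'}}\sum_{\epsilon\in\{-1,0,1\}^{m'}}\phi_\eta(\epsilon\cdot\hat b),\qquad
\hat\Sigma=\sum_k\hat b_k .
\]
By symmetry, $\Theta$ is half the corresponding sum over all nonzero $\epsilon$. The density $\phi$
has Lipschitz constant $O(\eta^{-2}e^{-2U})$, and $3^m|\Delta|\le|D|e^{U+w}$. So on $\cB$,
\[
|\Theta-\tau\,\Xi\,e^w|\ll_{B,D}\eta^{-2}e^{-U}\big(\Sigma(U-J)+\sup D\big)+\frac{e^{\ell}}{\eta e^U}.
\]
Also $e^{-U}\Sigma(U)-\hat\Sigma=e^{-U}\Sigma(U-J)$. By \eqref{eq:Q}, we can fix $J$ so that, for
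large $n$, \eqref{eq:target} equals
\begin{equation}\label{eq:ends}
\Q\big(\one_{A_D(\ell)}\,\tilde\psi(\hat\Sigma)\exp(-\tau\,\Xi\,e^w)\big)+O(\varepsilon).
\end{equation}

\medskip\noindent\emph{Step 4: joining the ends.}
Put $x=-W(\ell)$ and $y=W(U)-W(U-J)$, and let $H\ge2B$. Define the events
\begin{itemize}
\item[$E_1$:] $x\ge H$, and $W(i)\le B$ for all integers $0\le i\le\ell$;
\item[$E_2$:] $y\ge H$, and $W(U-i)-W(U)\le B$ for all integers $0\le i\le J$;
\item[$E_3$:] $W(U)=w$, and $W(t)\le0$ for all $t\in[\ell,U-J]$.
\end{itemize}
Their intersection is contained in $\cB$, and it contains $\cB\cap\{Z_\ell\le e^{-H-B-4}\}$. Since
$\ell$ is chosen after $H$, \eqref{eq:Q} allows us to replace $\cB$ by $E_1\cap E_2\cap E_3$ in
\eqref{eq:ends}, again at a cost of $O(\varepsilon)$.

The events $E_1,E_2$ and the integrand of \eqref{eq:ends} depend only on the arrivals in $(0,\ell]$
and in $(U-J,U]$. Condition on these arrivals. Then $E_3$ asks the middle piece, of duration
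$U-J-\ell$, to go from $-x$ to $w-y$ without exceeding zero. By \eqref{eq:ford} and Stirling's
formula, on $E_1\cap E_2$ its probability is
\[
U^{-3/2}\sqrt{2\lambda/\pi}\;xy\,\big(1+O(B/H)+o(1)\big),
\]
where the $O$-constant is absolute and $o(1)\to0$ for fixed $x$ and $y$. By Lemma
\ref{lem:ballot}(i), this probability is always $O(xy\,U^{-3/2})$. The product $xy$ is integrable,
so dominated convergence applies. Define
\[
\Phi_\varepsilon(w)=\sqrt{2\lambda/\pi}\;e^{\kappa w}\,
\E{xy\,\tilde\psi(\hat\Sigma)\exp(-\tau\,\Xi\,e^w);\ A_D(\ell),\ E_1,\ E_2}.
\]
The two ends are independent and their laws do not involve $n$ or $w$. Hence
$\Phi_\varepsilon\in\cL$, and we have shown that
\[
\Phi_n^{D,\psi}(w)=\big(1+O(B/H)\big)\Phi_\varepsilon(w)+O(\varepsilon)+o(1).
\]
By Theorem \ref{thm:upper}, the left side is bounded in terms of $D$ and $\psi$. Choosing $H$ to be a
large multiple of $B/\varepsilon$ proves \eqref{eq:goal}.
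\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:compare}]
For (i), let $G=D'\setminus D$ and $U=n\log3-w$. Integrate the first expression in
\eqref{eq:Phin}, using $\int\psi=1$, and apply \eqref{eq:tilt}. For large $n$ this gives
\[
\int_w^{w+1}(\Phi_n^{D,\psi}-\Phi_n^{D',\psi})
\ll U^{3/2}e^{\kappa w}\,\p{N(U)=n,\ A_D(U)\setminus A_{D'}(U)}.
\]
By Theorem \ref{thm:upper} the right side is $O(h^{-1})$, which settles the case $|G|>1$. Otherwise
let $B\ge1$. Use Theorem \ref{thm:upper} when $|w|>B$ or $W^*(U)>B$, and \eqref{eq:first} in the
remaining case. The right side is then $O(h^{-1}e^{-c_1B}+e^{3B}|G|)$. Taking
$B=1+\frac14\log(1/|G|)$, or letting $B\to\infty$ if $|G|=0$, proves (i) with $c_2=c_1/4$.

For (ii), take $U=n\log3$. If $B$ is a sufficiently large absolute constant, then \eqref{eq:ford}
gives $\p{W^*(U)\le B,\ W(U)=0}\gg U^{-3/2}$. This event forces an arrival in $(U-B-1,U]$, so on it
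$\log\Sigma(U)\ge U-B-1$. By Lemma \ref{lem:ballot}(iv) and \eqref{eq:first}, there are absolute
constants $C\ge B+1$ and $h_0>0$ with the following property. If $|D|\le h_0$, then half of this
probability remains when we also require $\log\Sigma(U)\le U+C$ and $A_D(U)$. By \eqref{eq:tilt},
\[
\int_{U-C}^{U+C}\rho_n^D(v)\,dv\gg e^{(1-\beta)U}U^{-3/2}.
\]
Hence $\int_{-C-1}^{C}\Phi_n^{D,\psi}(w)\,dw\gg1$, and we let $n\to\infty$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Theorem \ref{thm:main} leaves some questions about $F$ open. We have not computed its mean, and we
have not shown that it is nonconstant. The proof shows that $F$ is constant exactly when
$\int\sigma^{-\kappa-2\pi i\lambda l}\,\mu(d\sigma)=0$ for every integer $l\ne0$, and we see no reason
for such a coincidence. \citet{GS} leave the corresponding question open for their periodic factor.
Our argument also gives no rate of convergence in \eqref{eq:main}.

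Two extensions seem worth pursuing. One is to let the ratio $c$ tend to $1$ with $x$. The other is
to count the integers with at most $j$ divisors in every interval $[t,ct)$, for fixed $j\ge2$. The
second problem involves simultaneous equalities between subset sums, of the kind studied by
\citet{FGK}, and it would probably need a version of Lemma \ref{lem:super} in several dimensions.

\end{document}
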